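\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sJ}{\mathsf J}
\newcommand{\eps}{\epsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}{\mathrm{Pr}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
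\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Coloured plane partitions and theta functions]{Coloured plane partitions \\ and the Riemann theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G<\SL_3(\C)$ be an abelian group of order $r>1$ acting freely away from the origin. We prove a complete asymptotic expansion for the modulus of the generating function of $G$-coloured plane partitions at the boundary of its domain of convergence, valid for all complex colour weights with smooth spectral curve. The leading term is the product of the $r$-th power of MacMahon's function, an exponential governed by a Ronkin volume, and the Riemann theta function of a curve of genus $(r-1)/2$, evaluated at a large multiple of a regulator class. This is a three-dimensional counterpart of the theta function formula for coloured partitions. We deduce the asymptotic location of the zeros of the generating function, and show that it has no product formula of MacMahon type.
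\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\em plane partition} is a finite subset $\alpha\subset\N^3$ which is closed under decreasing any coordinate; its elements are called {\em boxes}. Counting by the number of boxes gives MacMahon's function
\[M(t)=\sum_\alpha t^{|\alpha|}=\prod_{n>0}(1-t^n)^{-n}.\]
Its behaviour as $t\to1$ was found by Wright \cite{Wr}: for certain constants $c_k$,
\begin{equation}\label{wright}
\log M(e^{-x})\sim\frac{\zeta(3)}{x^2}+\frac1{12}\log x+\sum_{k\ge0}c_kx^{2k}.
\end{equation}

A diagonal subgroup $G<\SL_d(\C)$ of order $r$ colours the points of $\N^d$ by its characters. Counting the boxes of each colour separately gives a series $Z^G(t_0,\dots,t_{r-1})$; put $t=\prod t_c$. For $d=2$ this series is completely understood. It equals $\prod_{n>0}(1-t^n)^{-r}$ times the theta function of the root lattice $A_{r-1}$; see \cite[Theorem 2.1]{DOS}. For $d=3$ it is, up to signs, the Donaldson--Thomas series of the orbifold $[\C^3/G]$. Young \cite{Yo} found product formulae for it when the crepant resolution of $\C^3/G$ has no compact divisor. Davison, Ongaro and Szendr\H oi \cite{DOS} studied the general case. They conjectured that $Z^G/M(t)^r$ has non-negative coefficients, and observed that already for the group $\mu_3(1,1,1)$ there seems to be no product formula.

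In this paper we show what takes the place of the two-dimensional formula when $\C^3/G$ has an isolated singularity. Write $t_c=s_ce^{-\eps}$ with $\prod s_c=1$. The weights $\bs=(s_c)$ determine a curve $\Sigma$ of genus $(r-1)/2$, the mirror curve of $\C^3/G$. Theorem~\ref{main} states that whenever $\Sigma$ is smooth,
\[|Z^G|=M(t)^r\exp\left(\frac{V-\zeta(3)/r}{\eps^2}+\frac{V_1}{\eps}\right)\left(C\,\|\theta\|\Big(\frac{\Xi}{\eps}+\xi_0\Big)+O(\eps)\right)\]
as $\eps\to0$, and that the expansion continues to all orders. Here $\theta$ is the Riemann theta function of $\Sigma$, the class $\Xi$ is the regulator of its coordinate functions, and $V$ is the volume under its Ronkin function. By \eqref{wright}, the factor $M(t)^r$ of \cite{DOS} is the only power of $M(t)$ that absorbs the logarithmic term of $\log|Z^G|$. Corollary~\ref{zeros} describes the zeros of $Z^G$ and rules out a product formula.

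The coefficient $V$ has a history. For positive weights, the Ronkin function is the limit shape of the crystal \cite{CK,OR,KOS}, and Ooguri and Yamazaki \cite{OY} derived $\log Z\sim V/\eps^2$ by a physical argument. Semenyakin \cite{Se} studied the same leading order through a WKB analysis of the Kasteleyn operator in a magnetic flux. That operator and its commuting magnetic translations are also our starting point. Ronkin volumes in genus one are evaluated in \cite{Za}. We know of no earlier result beyond the leading order, or for complex weights, in the presence of compact divisors. Recursive descriptions of the coefficients of $Z^G$ come from wall-crossing \cite{MP,BDLP}; for an approach through T-systems see \cite{Ts}. Theta functions are familiar from multi-cut matrix models and tilings of domains with holes \cite{BDE,BGG}, and from periodic dimer models on the Aztec diamond and the hexagon \cite{BB,HK}. Regulators enter the spectral theory of quantum curves in \cite{DKS}.

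Section 2 states the results. Section 3 translates the problem into dimers. In Section 4 we deduce the theorem from an expansion of the logarithmic derivatives of $Z^G$; the power of $M(t)$ is found by continuing to a point where the weights are roots of unity. The expansion itself is proved in Section 5, where we show that the Kasteleyn operator acts semiclassically as a Cauchy--Riemann operator on $\Sigma$. We use superpositions of coherent states in the manner of \cite{PU}. The reduction to a $\bar\partial$-problem is in the spirit of \cite{MS}.

\medskip
\noindent{\bf Notation} \ Indices $i,j,k\in\{1,2,3\}$ are read modulo $3$, colours $c$ are read modulo $r$, and $\varsigma=e^{2\pi i/r}$. The standard basis of $\Z^3$ is $e_1,e_2,e_3$. We put
\[L_k=\{v\in\Z^3:v_1+v_2+v_3=k\},\qquad \ell_j=e_{j+2}-e_{j+1},\qquad\lambda_j=r\ell_j,\]
and write $\Pi\subset\R^3$ for the plane spanned by $L_0$. The map
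\[\sJ v=(v_2-v_3,\ v_3-v_1,\ v_1-v_2)\]
is antisymmetric, and $\sJ^2=-3$ on $\Pi$.

\section{Plane partitions: asymptotics}

\subsection{The setup}
Let $G=\mu_r(a_1,a_2,a_3)$ with $r>1$, where $a_1+a_2+a_3\equiv0$ and each $a_j$ is prime to $r$. These are the nontrivial finite diagonal subgroups of $\SL_3(\C)$ acting freely away from the origin, the class considered in \cite[Section 4.5]{DOS}. The order is odd, say $r=2g+1$.

The box $n\in\N^3$ has colour $\sum a_jn_j$. If $\alpha$ has $N_c(\alpha)$ boxes of colour $c$, we set
\[Z^G(\bt)=\sum_\alpha\prod_ct_c^{N_c(\alpha)}.\]
By Lemma~\ref{conv} this converges whenever $|t|<1$. For $\eps>0$ and $\bs$ in the torus $\T=\{\bs\in(\C^*)^r:\prod s_c=1\}$, write $Z(\bs,\eps)=Z^G(\bs e^{-\eps})$. Thus $t=e^{-r\eps}$.

\subsection{The spectral curve}
Define $\chi\colon\Z^3\to\Z/r$ by $\chi(v)=a_3v_2-a_2v_3$, so that $\chi(\ell_j)=a_j$. Given $\bs\in\T$, choose functions $\kappa_j\colon\Z/r\to\C^*$ with
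\begin{equation}\label{kappa}
\prod_j\frac{\kappa_{j+1}(c+\chi(e_j))}{\kappa_{j+2}(c+\chi(e_j))}=s_c,\qquad\prod_c\kappa_j(c)=1.
\end{equation}
For instance, take $\kappa_2=\kappa_3=1$ and solve for $\kappa_1$ recursively. Consider the $r\times r$ matrix $K(x)$ and its determinant:
\[(K(x)a)(c)=\sum_j\kappa_j(c)\,x_j\,a(c+\chi(e_j)),\qquad P(x)=\det K(x).\]
The form $P$ is invariant under the group $\Gamma$ of order $r$ generated by $x_j\mapsto\varsigma^{\chi(e_j)}x_j$. Hence $P-x_1^r-x_2^r-x_3^r$ is divisible by $x_1x_2x_3$. Up to multiplying the $x_j$ by $r$-th roots of unity, $P$ depends only on $\bs$; see \eqref{gauge}.

Let $\T^\circ\subset\T$ be the Zariski open set where the plane curve $\tilde\Sigma=\{P=0\}$ is smooth. It is nonempty by Section~\ref{fermat}, so it is connected and contains almost all positive weights. The group $\Gamma$ acts freely on $\tilde\Sigma$, and the {\em spectral curve} $\Sigma=\tilde\Sigma/\Gamma$ has genus $g$. The line $x_j=0$ gives a single point $p_j\in\Sigma$, with local coordinate $z_j=x_j/x_{j+1}$. Put $\Sigma^\circ=\Sigma\setminus\{p_1,p_2,p_3\}$, $X=x_1/x_3$ and $Y=x_2/x_3$.

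We attach three objects to this curve. The first is the {\em Ronkin volume}
\[V(\bs)=\frac4r\int_{\R^2}(\cR-\cR_0)\,dA,\]
where
\[\cR(u)=\int_{[0,2\pi]^3}\log|P(e^{u+i\phi})|\frac{d^3\phi}{(2\pi)^3},\qquad\cR_0(u)=r\max_ju_j.\]
The difference $\cR-\cR_0$ is an exponentially decaying function of $(u_1-u_3,u_2-u_3)$, and $dA$ is Lebesgue measure in these coordinates.

The second is the {\em regulator}. The form
\[\varrho=\log|X|\,d\arg Y-\log|Y|\,d\arg X\]
is closed on $\Sigma^\circ$ and has zero period around each $p_j$. We put
\[\Xi(\bs)=\pi^{-1}[\varrho]\in H^1(\Sigma,\R).\]

The third is the modulus of the Riemann theta function, as a function on $\Jac=H^1(\Sigma,\R)/H^1(\Sigma,\Z)$. Choose a symplectic basis of cycles, with period matrix $\Omega$. If $\xi$ has $A$-periods $\xi'$ and $B$-periods $\xi''$, then
\[\|\theta\|(\xi)=\Big|\sum_{n\in\Z^g}\exp\big(\pi i\,(n+\xi')^T\Omega\,(n+\xi')-2\pi i\,n\cdot\xi''\big)\Big|.\]
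Its zero set is the theta divisor $\Theta$.

\subsection{The main theorem}
Fix a connected, simply connected open set $\cU\subset\T^\circ$. Over $\cU$ we choose $\kappa$ holomorphically and a symplectic basis continuously, so that $\Jac$ becomes a fixed real torus.

\begin{theorem}\label{main}
Define $b(\bs,\eps)\ge0$, for a function $V_1$ on $\cU$, by
\[|Z(\bs,\eps)|=M(t)^r\exp\left(\frac{V(\bs)-\zeta(3)/r}{\eps^2}+\frac{V_1(\bs)}{\eps}\right)b(\bs,\eps).\]
There are smooth maps $V_1\colon\cU\to\R$, $C\colon\cU\to\R_{>0}$ and $\xi_0\colon\cU\to\Jac$ such that the following hold as $\eps\to0$, uniformly on compact subsets of $\cU$.
\begin{enumerate}
\item $b(\bs,\eps)=C(\bs)\,\|\theta\|\big(\Xi(\bs)/\eps+\xi_0(\bs)\big)+O(\eps)$.
\item There are smooth functions $g_k$ on $\cU\times\Jac$ such that, for every $N$,
\[b(\bs,\eps)^2=\sum_{0\le k<N}\eps^kg_k\big(\bs,\Xi(\bs)/\eps\big)+O(\eps^N).\]
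\item For positive weights, $b$ is bounded away from zero. Hence $\log Z$ has a complete asymptotic expansion.
\end{enumerate}
\end{theorem}

We identify the tangent spaces of $\T$ with $\{\eta\in\C^r:\sum\eta_c=0\}$.

\begin{corollary}\label{zeros}
\begin{enumerate}
\item Let $\bs\in\cU$, and let $\eps\to0$ along a sequence with $\Xi(\bs)/\eps\to\xi$ in $\Jac$. The zero divisor of $\eta\mapsto Z(\bs e^{\eps\eta},\eps)$ converges to the pullback of $\Theta$ under the surjection $\eta\mapsto\xi+\xi_0(\bs)+d\Xi(\eta)$. In particular, every point of $\T$ is a limit of zeros of $Z(\cdot,\eps)$.
\item The zero set of $Z^G$ in $\{0<|t|<1\}$ is not a union of hypersurfaces $\bt^{\mathbf n}=\mathrm{const}$. So $Z^G$ is not a product of factors $(1\pm\bt^{\mathbf n})^{\pm1}$ converging on this domain, as Young's series are on theirs.
\end{enumerate}
\end{corollary}

\begin{remark}\rm
The proof constructs $V_1$, $C$, $\xi_0$ and the $g_k$ from a linear recursion on $\Sigma$, but we do not give closed formulae for them. We also do not identify the higher terms with Gromov--Witten potentials. The positivity conjecture of \cite{DOS} is neither used nor proved here.
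\end{remark}

\subsection{The action $\mu_3(1,1,1)$}\label{mu3}
In this case
\[P=x_1^3+x_2^3+x_3^3-\psi\,x_1x_2x_3,\qquad\psi^3=\frac{(1+s_0+s_0s_1)^3}{s_0^2s_1},\]
and the theorem applies whenever $\psi^3\neq27$. This includes all positive weights other than $(1,1,1)$, where $Z$ is MacMahon's function. For these weights we can take $\psi>3$. The class $\Xi$ vanishes on the real oval. By Jensen's formula its period on a dual cycle is $\pm\frac23\cR(0)$, where $\cR(0)$ is the Mahler measure of $P$. So $b$ is, to leading order, a periodic function of $1/\eps$ with period $3/(2\cR(0))$.

\section{Plane partitions: combinatorics}

\subsection{Convergence}
\begin{lemma}\label{conv}
The series $Z^G$ converges absolutely and locally uniformly on $\{0<|t|<1\}$.
\end{lemma}
\begin{proof}
Let $|\alpha|=n$, and divide the boxes into three classes according to which coordinate is largest, breaking ties by the index. A line parallel to the first axis meets the first class in an interval. Since $a_1$ is prime to $r$, the colours on this interval are equidistributed up to an error of $1$. If the line with coordinates $(n_2,n_3)$ meets the class, then $(1+\max(n_2,n_3))(1+n_2)(1+n_3)\le n$, so there are $O(n^{2/3})$ such lines. The other classes are treated in the same way. Thus $N_c(\alpha)=n/r+O(n^{2/3})$. The number of plane partitions of $n$ is $e^{O(n^{2/3})}$, and the claim follows.
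\end{proof}

\subsection{Dimers}
From now on $h=\eps/6$ and $u(v)=h\sJ v\in\Pi$. For $u\in\Pi$ put $m(u)=e^{\max u_j}$. Functions on $\Pi$ are regarded as functions of $v\in\Z^3$ through $u(v)$.

Consider the honeycomb graph with white vertices $w\in L_1$, black vertices $b\in L_2$, and an edge of type $j$ from each $w$ to $w+e_j$. Its faces are indexed by $f\in L_0$; the face $f$ has the vertices $f+e_i$ and $f+e_i+e_j$ with $i\ne j$. The {\em Kasteleyn operator} is $K=K_1+K_2+K_3$, where
\[(K_j\psi)(w)=\kappa_j(\chi(w))\,e^{u_j(w)}\,\psi(w+e_j).\]

The ratio of two solutions $\kappa,\kappa'$ of \eqref{kappa} is a closed multiplicative cochain on this graph, with trivial holonomy along each $\lambda_j$. Hence
\begin{equation}\label{gauge}
\kappa_j'(\chi(w))=\mathsf g(w)^{-1}\kappa_j(\chi(w))\,\mathsf g(w+e_j),
\end{equation}
where $\mathsf g(v)=\varsigma^{n\cdot v}\mathsf g_k(\chi(v))$ on $L_k$, for some $n\in\Z^3$ and some functions $\mathsf g_k$.

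{\em Sector $j$} is the set of vertices where $u_j$ is the largest coordinate of $u$; equivalently, $v_{j+1}\ge1$ and $v_{j+2}\le0$. The {\em ground matching} uses the edges of type $j$ in sector $j$. Plane partitions correspond to the perfect matchings that differ from it in finitely many edges, the box $n$ lying over the face $\sum n_j\ell_j$; see \cite{Ke}. Adding a box over $f$ replaces the edge of type $i+2$ at $f+e_i$ by the edge of type $i+1$, for each $i$. By \eqref{kappa}, this multiplies the product of the edge weights by $s_{\chi(f)}e^{-6h}=t_{\chi(f)}$.

When $Z\ne0$, give $\alpha$ the complex probability $Z^{-1}\prod t_c^{N_c(\alpha)}$. Let $\pr_j(w)$ be the probability of the edge of type $j$ at $w$, and let $\pr^0_j$ be the indicator function of sector $j$. Let $H(f)$ be the expected number of boxes over $f$. The rule for adding a box gives
\begin{equation}\label{height}
H(f)=\sum_{k\ge0}(\pr_j-\pr_j^0)(f+e_{j+2}+k\ell_j),\qquad
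t_c\frac{\partial\log Z}{\partial t_c}=\sum_{\chi(f)=c}H(f).
\end{equation}
The first formula holds for each $j$. By Lemma~\ref{conv}, $\pr_j-\pr_j^0$ is summable against any polynomial.

\subsection{A comparison lemma}
Put $\tilde K=m^{-1/2}Km^{-1/2}$, an operator with bounded entries.

\begin{lemma}\label{compare}
Let $\bs$ lie in a compact set, let $h$ be small, and assume $Z\ne0$. Suppose that for every white $w$ with $|u(w)|\le7\log(1/h)$ there is a finitely supported function $\psi_w$ on $L_2$ with
\[\|\psi_w\|_\infty\le h^{-C},\qquad\|\tilde K\psi_w-\delta_w\|_1\le\tfrac12 .\]
Then there is a kernel $\tilde K^{-1}(b,w)$, bounded by $h^{-C'}$ with $C'$ depending only on $C$, such that $\tilde K^{-1}\tilde K=1$ and
\[\pr_j(w)=\tilde K(w,w+e_j)\,\tilde K^{-1}(w+e_j,w).\]
Consequently $|\psi(b)-\tilde K^{-1}(b,w)|\le h^{-C'}\|\tilde K\psi-\delta_w\|_1$ for every finitely supported $\psi$.
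\end{lemma}

\begin{proof}
A {\em step} goes from a white vertex $w$ to its ground partner $b=w+e_i$, and then to $w'=b-e_j$ with $j\ne i$. Give it the weight $|\tilde K(w',b)/\tilde K(w,b)|$. We claim that the paths of $n$ steps which start at a given vertex and stay in $|u|\ge6\log(1/h)$ have total weight $O(e^{-hn})$.

Call a step {\em main} if $u_j(b)\ge u_i(b)-2\log(1/h)$. The other steps have weight $O(h^2)$. For a main step, the third coordinate $u_k$ is far below $u_i$ and $u_j$. The step preserves $w_k$, hence the sector, and a main step following it goes in the same direction $\pm\ell_k$. Its weight is
\[|\kappa_j(\chi(w'))/\kappa_i(\chi(w))|\,e^{-3h|w_k-1/2|}.\]
Along a run of main steps the colours cycle through $\Z/r$, so by \eqref{kappa} the product of the $\kappa$-factors is bounded. The total weight is therefore $O\big((e^{-3h/2}+O(h^2))^n\big)$, proving the claim.

Plane partitions inside a cube of side $n$ are the matchings of a finite hexagonal region. Let $Z_n$ be their generating function and $\tilde K_n$ the restriction of $\tilde K$ to the region. By Kasteleyn's theorem \cite{Ke}, $\det\tilde K_n$ is $\pm Z_n$ times the weight of the ground matching, and the edge probabilities are $\tilde K(w,b)\tilde K_n^{-1}(b,w)$.

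Superimpose on the ground matching a matching of the region with $b$ and $w$ removed. This produces a self-avoiding path of steps from $w$ to the partner of $b$, and exchanging the edges along it gives a perfect matching. So $|\tilde K_n^{-1}(b,w)|$ is at most a constant times $Z_n(|\bt|)/|Z_n(\bt)|$ times the total weight of such paths. A self-avoiding path visits each of the finitely many vertices with $|u|<6\log(1/h)$ at most once. The claim thus gives a bound independent of $n,b,w$, for fixed $\bs$ and $h$. A subsequential limit $\tilde K^{-1}$ is a bounded left inverse of $\tilde K$ that computes the $\pr_j$.

It remains to make the bound uniform. For $|u(w)|>7\log(1/h)$, expand the inverse of $\tilde K$ as a Neumann series around the ground matching, and truncate after $C''/h$ steps. By the claim, for large $C''$ this gives a function $\psi_w$ with $\|\psi_w\|_\infty=O(1/h)$ and $\|\tilde K\psi_w-\delta_w\|_1\le\frac12$. Now for every $w$,
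\[\tilde K^{-1}(b,w)=\psi_w(b)-\big(\tilde K^{-1}(\tilde K\psi_w-\delta_w)\big)(b).\]
Taking the supremum over $w$ gives $\sup|\tilde K^{-1}|\le2\sup_w\|\psi_w\|_\infty$.
\end{proof}

\section{Plane partitions: geometry}

\subsection{Variation of the spectral curve}
For a tangent vector $\eta$ at $\bs\in\cU$, let $\dot P$ be the corresponding variation of $P(X,Y,1)$. Then
\[\varpi_\eta=\frac{\dot P\,d\log X}{Y\partial_YP}\]
is a holomorphic differential on $\Sigma$. Write $\|\varpi\|^2=\frac i2\int_\Sigma\varpi\wedge\bar\varpi$.

\begin{lemma}\label{vary}
\begin{enumerate}
\item The matrix $K(x)$ has corank one on $\tilde\Sigma$. Each coordinate of its kernel vector has $g$ zeros on $\Sigma$, none of them at the $p_j$.
\item The map $\eta\mapsto\varpi_\eta$ is onto $H^0(\Sigma,\Omega^1)$, and $d\Xi(\eta)=\pi^{-1}[\im\varpi_\eta]$. In particular $\Xi$ is a submersion.
\item The Levi form of $V$ is $\partial\bar\partial V(\eta,\bar\eta)=\frac1{2\pi}\|\varpi_\eta\|^2$.
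\end{enumerate}
\end{lemma}

\begin{proof}
We use the usual facts on determinantal curves \cite{Be}. Smoothness forces corank one. The cokernels $\mathcal E,\mathcal E'$ of $K,K^T\colon\cO(-1)^r\to\cO^r$ are line bundles of degree $r(r-1)/2=rg$ on $\tilde\Sigma$, and $\mathcal E\otimes\mathcal E'\cong\cO(r-1)$. The coordinates of the kernel vector are sections of $\mathcal E'$. At $x_j=0$ the matrix is cyclic bidiagonal, so if one coordinate vanished they all would. This proves (1).

Since $H^1(\mathcal E'(-1))=0$, tensoring the presentation of $\mathcal E$ with $\mathcal E'$ shows that $H^0(\mathcal E')^r\to H^0(\mathcal E\otimes\mathcal E')$ is onto. That is, the entries of $\adj K$ span the forms of degree $r-1$. These entries are eigenvectors for $\Gamma$, so the variations $\Tr(\adj K\cdot\dot K)$ coming from variations of $\kappa$ span the invariant forms of degree $r$. The normalisation in \eqref{kappa} fixes just the coefficients of the $x_j^r$. By \eqref{gauge}, varying $\bs$ therefore gives every invariant $\dot P$ divisible by $x_1x_2x_3$, and so every holomorphic differential. At fixed $X$ the variation of $\log Y$ is $-\dot P/(Y\partial_YP)$. Hence the variation of $\varrho$ is $\im\varpi_\eta$ plus an exact form, proving (2).

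Finally, $V$ is $1/(r\pi^2)$ times the integral of $\log|P|-\cR_0$ over $(\C^*)^2$, with respect to Lebesgue measure in $(\log X,\log Y)$. The Levi form of $\log|P|$ in the direction $\eta$ is $\frac\pi2|\dot P|^2\delta(P)$, whose integral is $\frac\pi2\cdot r\|\varpi_\eta\|^2$. This proves (3).
\end{proof}

We give $\Jac$ the complex structure for which $\varpi\mapsto[\im\varpi]$ is complex linear. Then $d\Xi$ is complex linear, and $\Theta$ is an irreducible ample divisor. Away from $\Theta$, the Levi form of $\log\|\theta\|^2$ in the direction $[\im\varpi]$ is $-\pi\|\varpi\|^2$.

\subsection{The Fermat point}\label{fermat}
Let $\bs_F=(\varsigma,\dots,\varsigma)$, and write $K(x)=\sum x_jM_j$ at this point. By \eqref{kappa}, the matrices $M_1^{-1}M_2$ and $M_1^{-1}M_3$ commute up to the factor $\varsigma$. Conjugating by them shows that $P$ is invariant under $\mu_r^3$, so
\[P=x_1^r+x_2^r+x_3^r.\]
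Thus $\bs_F\in\T^\circ$. The class of $\varrho$ is invariant under $\mu_r^3$, and the quotient curve is rational, so $\Xi(\bs_F)=0$.

At this point $Z=M(\varsigma e^{-\eps})$. Its asymptotics are classical \cite{Al}, and we recall the little we need. In
\[\log M(\varsigma e^{-\eps})=\sum_{k\ge1}\frac1k\,\frac{\varsigma^ke^{-k\eps}}{(1-\varsigma^ke^{-k\eps})^2},\]
the terms with $r\mid k$ give $\frac1r\log M(e^{-r\eps})$. The terms with $k\equiv c\not\equiv0$ give $(4r\sin^2(\pi c/r))^{-1}\log\eps+O(1)$. Since $\sum_{c\ne0}(4\sin^2(\pi c/r))^{-1}=(r^2-1)/12$, we get
\begin{equation}\label{root}
\log|Z(\bs_F,\eps)|=\frac{\zeta(3)}{r^3\eps^2}+\frac r{12}\log\eps+O(1).
\end{equation}

\subsection{Logarithmic derivatives}
Let $\cO\subset\cU\times\Jac$ be open. We say that a function $F(\bs,\eps)$ {\em has an expansion on} $\cO$ if there are smooth functions $F_k$ on $\cO$ such that, for every $N$,
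\[F(\bs,\eps)=\sum_{k_0\le k<N}\eps^kF_k(\bs,\xi)+O(\eps^N),\qquad\xi=\Xi(\bs)/\eps,\]
uniformly when $(\bs,\xi)$ stays in a compact subset of $\cO$. Since $\Xi$ is a submersion, every point of $\cO$ is a limit of such pairs as $\eps\to0$. The coefficients are therefore unique.

\begin{proposition}\label{key}
There is a smooth map $\xi_0\colon\cU\to\Jac$ such that the following hold on $\cO=\{(\bs,\xi):\xi+\xi_0(\bs)\notin\Theta\}$.
\begin{enumerate}
\item On compact subsets of $\cO$ we have $Z\ne0$ for small $\eps$. The derivatives $d_\bs\log Z$ and $\partial_\eps\log Z$ have expansions on $\cO$.
\item Their leading terms are $\beta(\bs)\eps^{-2}$ and $-2V(\bs)\eps^{-3}$, where $\beta$ is a smooth $(1,0)$-form on $\cU$.
\item If $\bs_F\in\cU$, then $(\bs_F,0)\in\cO$.
\end{enumerate}
\end{proposition}

The proof occupies Section 5. To integrate these expansions we use the following lemma.

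\begin{lemma}\label{integrate}
Let $F(\bs,\eps)$ be real and continuously differentiable. Suppose that $d_\bs F$ and $\eps\partial_\eps F$ have expansions on all of $\cU\times\Jac$, starting at $\eps^{-2}$, with leading coefficients independent of $\xi$. Then, locally on $\cU$,
\[F=F_{-2}(\bs)\eps^{-2}+F_{-1}(\bs)\eps^{-1}+c\log\eps+F^+,\]
where $c$ is a constant, $F_{-2}$ and $F_{-1}$ are smooth, and $F^+$ has an expansion starting at $\eps^0$. The leading coefficients of $d_\bs F$ and $\eps\partial_\eps F$ are $dF_{-2}$ and $-2F_{-2}$.
\end{lemma}

\begin{proof}
Choose local coordinates $(\Xi,\bs')$ on $\cU$. Let $\varphi$ be the $N$-th convolution power of the indicator function of $[0,1]^{2g}$, and put
\[\bar F=\int F(\Xi+\eps y,\bs',\eps)\,\varphi(y)\,dy.\]
The Fourier transform of $\varphi$ vanishes to order $N$ at the nonzero lattice points. So if $A$ is periodic and $q$ is a polynomial of degree less than $N$, then $\int q(y)A(\xi+y)\varphi(y)\,dy$ is independent of $\xi$. By Taylor's formula, $d_\bs\bar F$ and $\eps\partial_\eps\bar F$ are then Laurent polynomials in $\eps$ with coefficients smooth in $\bs$, up to $O(\eps^{N-3})$. Integrating first in $\eps$ at one point, and then in $\bs$, shows that $\bar F$ is $c\log\eps$ plus such a Laurent polynomial, to the same accuracy. Finally
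\[\bar F-F=\eps\int\!\!\int_0^1y\cdot\partial_\Xi F(\Xi+\tau\eps y,\bs',\eps)\,\varphi(y)\,d\tau\,dy\]
has an expansion starting at $\eps^{-1}$, with leading coefficient independent of $\xi$. As $N$ is arbitrary and the coefficients are unique, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We first remove the singularities along $\Theta$. Consider the entire function
\[\cZ(\eta)=Z(\bs e^{\eps\eta},\eps)\exp(-\beta(\bs)\eta/\eps).\]
Since $\Xi(\bs e^{\eps\eta})/\eps=\xi+d\Xi(\eta)+O(\eps)$, Proposition~\ref{key} applies outside the complex hypersurface
\[\Theta_{\bs,\xi}=\{\eta:\xi+\xi_0(\bs)+d\Xi(\eta)\in\Theta\}.\]
There $d_\eta\log\cZ$ has an expansion starting at $\eps^0$. Fix $\eta_0\notin\Theta_{\bs,\xi}$ and integrate along paths. We obtain an expansion of $\cZ(\eta)/\cZ(\eta_0)$, locally in $(\bs,\xi,\eta)$, with nowhere vanishing leading coefficient. Multiplying by logarithmic derivatives gives expansions of
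\[\frac{d_\bs\cZ-\eps^{-2}\beta\cZ}{\cZ(\eta_0)}\qquad\text{and}\qquad\frac{\eps\partial_\eps\cZ+2V\eps^{-2}\cZ}{\cZ(\eta_0)},\]
both starting at $\eps^{-1}$. All three functions are holomorphic in $\eta$. At a point of $\Theta_{\bs,\xi}$, each equals its mean over a small circle in a complex line, and the circle can be chosen to avoid $\Theta_{\bs,\xi}$. So the three expansions hold for all $\eta$.

Let $\|\cZ\|$ be the $L^2$ norm on the unit ball. By the above, $F=\log\|\cZ\|$ satisfies the hypotheses of Lemma~\ref{integrate}, with $F_{-2}=V$ and $dV=\re\beta$. Writing $|Z|=e^F|\cZ(0)|/\|\cZ\|$, we find
\begin{equation}\label{pre}
|Z|=\eps^c\exp(V\eps^{-2}+V_1\eps^{-1})\,\tilde b.
\end{equation}
Locally in $(\bs,\xi)$, the factor $\tilde b$ is the modulus of a function with an expansion starting at $\eps^0$. By uniqueness, the coefficients $\tilde g_k$ of $\tilde b^2$ glue to smooth functions on $\cU\times\Jac$. Moreover $\tilde b=\tilde g_0^{1/2}+O(\eps)$, and $\tilde g_0>0$ on $\cO$. The exponent $c$ is locally constant, hence constant on the connected set $\T^\circ$.

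Next we identify $\tilde g_0$. Fix $(\bs,\xi)$ and approach it through pairs $(\bs_n,\Xi(\bs_n)/\eps_n)$. By \eqref{pre}, a suitable multiple of $\cZ$ converges to an entire function $\cZ_0$ with
\begin{equation}\label{limit}
|\cZ_0(\eta)|^2=\exp\big(d^2V(\eta,\eta)+2\,dV_1(\eta)\big)\,\tilde g_0(\bs,\xi+d\Xi(\eta)).
\end{equation}
So $\tilde g_0(\bs,\cdot)$ is locally a positive smooth multiple of the squared modulus of a holomorphic function. Its divisor is supported on the irreducible divisor $\Theta-\xi_0$, and has some multiplicity $n\ge0$ there. The function
\[\log\tilde g_0(\bs,\cdot)-n\log\|\theta\|^2(\cdot+\xi_0)\]
is then smooth on $\Jac$. By \eqref{limit} and Lemma~\ref{vary}, its Levi form in the direction $d\Xi(\eta)$ is
\[-\tfrac1\pi\|\varpi_\eta\|^2+\tfrac n\pi\|\varpi_\eta\|^2.\]
A function on a compact torus has no definite Levi form. Hence $n=1$, and the function is pluriharmonic and so constant. Thus $\tilde g_0$ is a positive multiple of $\|\theta\|^2(\cdot+\xi_0)$.

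At the Fermat point $\xi=0$ for all $\eps$, and $\tilde g_0(\bs_F,0)>0$ by Proposition~\ref{key}(3). Comparing \eqref{pre} with \eqref{root} gives $c=r/12$. Dividing \eqref{pre} by $M(e^{-r\eps})^r$ and using \eqref{wright} proves (1) and (2).

For (3), let $\bs$ be positive. Then $\beta=2\partial V$ is real on real vectors, because $V(\bar\bs)=V(\bs)$. Since $Z^G$ has positive coefficients, $|\cZ(i\eta)|\le|\cZ(0)|$ for real $\eta$. If $b$ were not bounded below, some limit $\cZ_0$ would vanish at $0$. It would then vanish on all imaginary vectors, and hence identically, contradicting \eqref{limit}. \qed

\subsection{Proof of Corollary~\ref{zeros}}
Part (1) follows from \eqref{limit} and Hurwitz's theorem, together with the density of $\T^\circ$ in $\T$.

Suppose that (2) fails. Then the zeros of each $Z(\cdot,\eps)$ form a union of hyperplanes in the coordinates $\log\bs$. By (1), the preimage of $\Theta$ in the universal cover of $\Jac$ is a union of hyperplanes too. So $\Theta$ is a translate of a subtorus, and as it is ample, $g=1$.

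We are now in the situation of Section~\ref{mu3}, and $\Theta$ is a point. Given $\bs\in\cU$, there is a line of zeros passing within $O(\eps)$ of $\bs$. By Theorem~\ref{main}(1), $\Xi/\eps+\xi_0$ stays close to $\Theta$ along this line in a fixed neighbourhood of $\bs$, so $\Xi$ varies there by $O(\eps)$. In the limit, the fibre of $\Xi$ through $\bs$ contains a piece of a line in $\log\bs$. By Lemma~\ref{vary}(2), the same holds for the fibre of $\psi$. But the general fibre of $\psi$ is birational to the curve $\{m_1m_2m_3=1,\ m_1+m_2+m_3=\psi\}$ of genus one, and so contains no such piece. \qed

\section{Proof of Proposition~\ref{key}}

\subsection{Wave packets}
On the universal cover of $\Sigma^\circ$ write $x_j=e^{u_j+i\phi_j}$ with $u,\phi\in\Pi$. This embeds $\Sigma^\circ$ in the product of $\Pi$ and the torus dual to $L_0\cap\ker\chi$. In the induced metric, $\Sigma^\circ$ has three ends, which converge exponentially to flat cylinders. The projection of $\Sigma^\circ$ to $\Pi$ is the {\em amoeba} $\mathfrak A$. Its $j$-th end is asymptotic to the ray spanned by $u(\ell_j)$.

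For $p$ in the universal cover, define
\[\Psi_p(v)=\exp\Big(i\phi(p)\cdot v-\frac i{3h}\int^p\varrho-\frac{|y|^2}{2h}\Big),\qquad y=u(v)-u(p).\]
Since $\varrho=-\sJ u\cdot d\phi$, we have
\begin{equation}\label{dPsi}
h\,d_p\Psi_p=(y\cdot\sigma)\,\Psi_p,\qquad\sigma=du+\tfrac i3\sJ\,d\phi.
\end{equation}
The identity $d\varrho=0$ gives $|\sigma|^2=|du|^2+\frac13|d\phi|^2$ on complex tangent vectors. So $\sigma\colon T_\C\Sigma^\circ\to\Pi_\C$ is uniformly invertible.

An {\em amplitude} on $L_k$ is a smooth function $a(p,c)$ such that $a(p,\chi(v))\Psi_p(v)$ descends to $\Sigma^\circ$ for every $v\in L_k$. Amplitudes are the sections of a flat unitary bundle of rank $r$. This bundle depends on $h$ only through a tensor factor $\mathcal F_\xi$, the flat line bundle on $\Sigma$ with holonomy $\exp(2\pi i\oint\xi)$, where $\xi=\Xi/\eps$. Put
\[\cW a(v)=\int_{\Sigma^\circ}a(p,\chi(v))\,\Psi_p(v)\,d\mathrm{area}(p).\]
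{\em Dual amplitudes} $a^*$ and the functions $\cW a^*$ are defined in the same way using $\bar\Psi_p$.

For $\nu\in\R^3$ let $\omega_\nu=\prod_j(e^{u_j}/m)^{\nu_j}$, which is comparable to $|z_j|^{\nu_j}$ near $p_j$. A {\em weight} is a function $\omega=m^k\omega_\nu$ with $k\in\R$. An amplitude has weight $\omega$ if it and all its derivatives are $O(\omega)$. In that case
\[\cW a=O(\omega\gamma),\qquad\gamma=\exp(-\dist(u,\mathfrak A)^2/4h).\]
An {\em admissible operator} of weight $\omega$ is a finite sum of operators
\[\psi(v)\mapsto\varphi(u(v),\chi(v),h)\,\psi(v+n),\]
where $\varphi$ is smooth and all its derivatives are $O(\omega\,e^{M\dist(u,\mathfrak A)})$ for some $M$. For example, $K$ is admissible of weight $m$.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item Let $A$ be admissible of weight $\omega'$. There is a formal series $\hat A=\sum h^kA_k$ of differential operators, with $A_k$ of order at most $k$ and with coefficients of weight $\omega'$, such that for $a$ of weight $\omega$,
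\[A\cW a=\cW\Big(\sum_{k<N}h^kA_ka\Big)+O(h^N\omega\omega'\gamma).\]
\item There are differential operators $Q_k$ with coefficients of weight $1$, where $Q_0$ is a positive function bounded below, such that
\[\sum_v\cW a^*(v)\,\cW a(v)\sim\langle a^*,a\rangle:=\sum_{k\ge0}h^k\int_{\Sigma^\circ}a^*\cdot Q_ka\]
whenever the product of the two weights decays exponentially at each end.
\end{enumerate}
The $A_k$ and $Q_k$ are independent of $\xi$, and depend smoothly on $\bs$ if $A$ does.
\end{lemma}

\begin{proof}
(1) We have
\[\Psi_p(v+n)=\Psi_p(v)\exp\big(i\phi\cdot n-y\cdot\sJ n-\tfrac h2|\sJ n|^2\big).\]
So $A$ multiplies the integrand of $\cW a$ by a smooth matrix function of $(p,y,h)$, of at most exponential growth in $y$. Expand it in $y$ and $h$ to order $2N$. Because of the Gaussian, the remainder contributes $O(h^N\omega\omega'\gamma)$. By \eqref{dPsi}, each coordinate of $y$ acts on $\Psi_p$ as $h$ times a vector field. Integrate by parts repeatedly. Each integration gains a factor $h$, and either removes one factor $y$ and differentiates the amplitude or a coefficient, or removes two factors $y$. This gives the $A_k$.

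(2) Apply Poisson summation to $\sum_{\chi(v)=c}\bar\Psi_{p'}(v)\Psi_p(v)$. For $p$ near $p'$ the result is, up to exponentially small terms, a constant multiple of
\[h^{-1}\exp\Big(-\frac{|u-u'|^2}{4h}-\frac{|\phi-\phi'|^2}{12h}+\frac{i\,\Upsilon(p,p')}h\Big),\]
where $\Upsilon$ is real and vanishes to third order on the diagonal. Since $\Sigma^\circ$ is embedded with a uniform tubular neighbourhood, the sum is exponentially small away from the diagonal, with Gaussian decay in $u-u'$. Laplace's method in $p$ gives the claim.
\end{proof}

By (2), a formal series of amplitudes supported in a disc is determined by its image under $\cW$ modulo $O(h^\infty)$. Hence $A\mapsto\hat A$ respects products, and respects transposes with respect to $\langle\ ,\ \rangle$.

\subsection{A line bundle of degree $g-1$}
We have $\hat K=K(x)+hK'+\cdots$. The matrix $K(x)/m$ has corank one uniformly on $\Sigma^\circ$; let $\mathcal N$ and $\mathcal C$ be its kernel and cokernel bundles. Block elimination, using invertible formal series of differential operators, brings $\hat K$ to the form
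\begin{equation}\label{block}
\begin{pmatrix}hD+O(h^2)&0\\0&K_{\mathrm{inv}}\end{pmatrix}.
\end{equation}
Here $K_{\mathrm{inv}}$ is the invertible part of $K(x)$, and $D\colon\mathcal N\to\mathcal C$ is induced by $K'$.

For a divisor $E=\sum E_jp_j$, let $\cA(E)$ be the space of amplitudes of weight $m^{-1/2}\omega_\nu$, where $\nu_j=\frac14-E_j$.

\begin{lemma}\label{bundle}
The operator $D$ is a Cauchy--Riemann operator for the conjugate complex structure on $\Sigma$. It defines a holomorphic line bundle $\cL=\cL_\bs\otimes\mathcal F_\xi$ of degree $g-1$ on the compact conjugate curve. The kernel and cokernel of $D\colon\cA(E)\to m\cA(E)$ are $H^0(\cL(E))$ and $H^1(\cL(E))$. The transpose of $D$ corresponds in the same way to the Serre dual of $\cL$.
\end{lemma}

\begin{proof}
In the proof of Lemma~\ref{calculus}, the term of $K$ that is linear in $y$ is $\sum_j((1+\sJ)y)_j\,x_j\partial_{x_j}K(x)$. Identify $\mathcal C$ with $\mathcal N$ using $\adj K$. This term then induces $y\cdot(1-\sJ)\mathbf P$, where $P_j=x_j\partial_{x_j}P$. Let $\mathsf Z$ be the vector field of type $(1,0)$ on $\Sigma^\circ$ with $d\log x(\mathsf Z)=-2\sJ\mathbf P$. It has no zeros, and $\sigma(\mathsf Z)=(1-\sJ)\mathbf P$. Therefore
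\begin{equation}\label{symbol}
D=-\mathsf Z+(\text{order zero}),\qquad d\log Y(\mathsf Z)=6P_1.
\end{equation}

Near $p_1$, the operator $D$ converges exponentially to the operator built in the same way from $K_2+K_3$ and the limiting cylinder. For $n\in\Z$, consider the section $a$ of $\mathcal N$ on this cylinder which has modulus $m^{-1/2}|z_1|^{n-1/2}$, and for which $a(p,\chi(v))e^{i\phi\cdot v}$ is independent of $p$ up to a positive factor when $v_1=n$. The angular integral shows that $\cW a$ is supported on the line $v_1=n$. On that line it is a Bloch wave times $e^{(3n-1)u_1(v)/2}$. Since $(u_2-u_3)(w)=h(1-3n)$ there, it is annihilated exactly by $K_2+K_3$. So these sections solve the limiting equation.

Solving a local $\partial$-equation removes the exponentially small difference between $D$ and its limit. Thus $D$ has a nonvanishing solution near $p_1$ which is asymptotic to the section with $n=1$. The same holds at $p_2$ and $p_3$. We use these frames to extend the bundle over the $p_j$. The statements about kernel, cokernel and transpose are now the standard Fredholm theory of $\bar\partial$ on a surface with cylindrical ends \cite{LM}. Our weights avoid the indicial roots, which are the half-integers.

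To find the degree, take a smooth section $a$ which agrees with these frames near the $p_j$, and fix $v\in L_2$. The function $a(p,\chi(v))e^{i\phi\cdot v}$ is a section of $\mathcal F_\xi$ over $\Sigma^\circ$, and winds $v_j-1$ times around $p_j$. Counted with the orientation of $\Sigma$, it has $g$ zeros from Lemma~\ref{vary}(1) and $-\deg\cL$ zeros from $a$. Since $\mathcal F_\xi$ is flat,
\[g-\deg\cL+\sum_j(v_j-1)=0,\]
and so $\deg\cL=g-1$.
\end{proof}

By Riemann's theorem, the set of $\xi$ with $H^0(\cL)\ne0$ is a translate $\Theta-\xi_0(\bs)$. This defines $\xi_0$, and $\cO$ is the set where $\cL$ has no cohomology.

\subsection{Magnetic translations}
For $\lambda\in L_0$ put
\[(U^\lambda\psi)(v)=e^{-\lambda\cdot u(v)}\psi(v+\lambda).\]
Conjugation by $U^\lambda$ acts on kernels by
\[(\Ad_\lambda T)(v,v')=e^{-\lambda\cdot u(v-v')}\,T(v+\lambda,v'+\lambda).\]
This is an action of $L_0$. On $K$ it only replaces $\kappa_j(c)$ by $\kappa_j(c+\chi(\lambda))$. The leading term of $\hat U^\lambda$ is $\bar x^{-\lambda}$ times a shift of colours. So $\hat U^\lambda$ maps $\cA(E)[[h]]$ isomorphically onto $\cA(E+\sum\lambda^{(j)}p_j)[[h]]$, where the $\lambda^{(j)}$ are the coordinates of $\lambda$.

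\begin{proof}[Proof of Proposition~\ref{key}(3)]
At $\bs_F$, the shifted functions $\kappa_j(c+\chi(\lambda))$ again solve \eqref{kappa}. By \eqref{gauge}, the composite of $U^\lambda$ with multiplication by a suitable $\mathsf g$ commutes with $K$. Multiplication by $\varsigma^{n\cdot v}$ moves wave packets by an automorphism of the Fermat curve which preserves $\varrho$ and fixes each $p_j\in\Sigma$. Taking leading terms, we see that $h^0(\cL(E))$ depends only on $\deg E$, for divisors $E$ supported on the $p_j$.

Let $n_0$ be the least degree in which it is nonzero. If $\deg E=n_0$, a nonzero section of $\cL(E)$ vanishes at none of the $p_j$. Now let $\deg E'=n_0+k$. Sections of $\cL(E'-ip_1-(k-i)p_2)$ for $0\le i\le k$ have distinct orders at $p_1$, so $h^0(\cL(E'))\ge k+1$. For large $k$, Riemann--Roch gives $h^0(\cL(E'))=n_0+k$. Hence $n_0\ge1$, and $H^0(\cL)=0$.
\end{proof}

From now on $(\bs,\xi)$ lies in a compact subset of $\cO$. By \eqref{block} and Lemma~\ref{bundle}, $\hat K$ has a formal inverse
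\[\hat K^{-1}=h^{-1}D^{-1}+O(1)\colon\ m\cA(0)((h))\to\cA(0)((h)).\]
If $E$ is linearly equivalent to an effective divisor, then $H^1(\cL(E))=0$. The kernel $\cH(E)$ of $\hat K$ on $\cA(E)[[h]]$ is then free of rank $\deg E$ over $\C[[h]]$. So is the kernel $\cH^*(E)$ of the transpose. These objects are built by iterating inverses of smooth families of operators, so they depend smoothly on $(\bs,\xi)$.

The operators $U_j=U^{\lambda_j}$ commute with $K$. Define, on compactly supported amplitudes,
\[\hat B_j=\hat K^{-1}-\hat U_j\hat K^{-1}\hat U_j^{-1}.\]
We state the next lemma for $j=1$; the other cases follow by cyclic symmetry. Choose a smooth function $\tau_0$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\tau(v)=\tau_0(-3hv_1)$. Then $\hat\tau$ is $1$ near $p_3$ and $0$ near $p_1,p_2$.

\begin{lemma}\label{finite}
We have $\hat B_1=h^{-1}\sum_{n=1}^ra_n\langle a_n^*,\cdot\rangle$ with $a_n\in\cH(rp_3)$ and $a_n^*\in\cH^*(rp_2)$, and $\Tr([\hat K,\hat\tau]\hat B_1)=-r$. For either $k=2$ or $k=3$, we can choose $a_n,a_n^*$ so that the product of their weights is $O(m^{-1}|z_k|^{-1/2})$ near $p_k$.
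\end{lemma}

\begin{proof}
The image of $h\hat B_1$ lies in $\cH(rp_3)$, and the image of its transpose lies in $\cH^*(rp_2)$. This gives the first claim.

Let $a\in\cH(rp_3)$. Then
\[[\hat K,\hat\tau]a=\hat K\hat\tau a=-\hat K(1-\hat\tau)a.\]
Both $(1-\hat\tau)a$ and $\hat U_1^{-1}\hat\tau a$ lie in $\cA(0)[[h]]$. Hence
\[\hat B_1[\hat K,\hat\tau]a=-(1-\hat\tau)a-\hat\tau a=-a.\]
This gives the trace. It also shows that the pairing $h^{-1}\langle a^*,[\hat K,\hat\tau]a\rangle$ between $\cH^*(rp_2)$ and $\cH(rp_3)$ is perfect, and that $(a_n)$ and $(-a_n^*)$ may be any pair of dual bases.

If $a\in\cH(np_3)$ and $a^*\in\cH^*(rp_2-np_3)$, the product of the weights allows integration by parts at $p_3$. So $\langle a^*,\hat K\hat\tau a\rangle=0$. Since $rp_2$ is linearly equivalent to $rp_3$, these two submodules have ranks $n$ and $r-n$, and each is the annihilator of the other. We can thus take $a_n\in\cH(np_3)$ and $a_n^*\in\cH^*(rp_2-(n-1)p_3)$. The exponents at $p_3$ add up to $(\frac14-n)+(\frac14+n-1)=-\frac12$. The case $k=2$ is the same, using $1-\hat\tau$ and the submodules $\cH^*(np_2)$.
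\end{proof}

\subsection{The inverse of the Kasteleyn operator}
Fix a large $N$. Regard $\hat B_j$ as a Laurent series in $h$ whose coefficients are finite sums of tensors $a\otimes a^*$. Truncate it after $h^N$ and apply $\cW\otimes\cW$, to get a kernel $B_j(b,w)$. We call a kernel {\em negligible} if it is $O(h^{N-M}e^{M|u(v)|+M|u(v')|})$ at $(v,v')$, with $M$ independent of $N$.

For $d=b-w$ we have $\lambda_j\cdot u(d)=rh(3d_j-1)$. Since $\sum d_j=1$, some $d_j$ is at least $1$. For such $j$ put
\[S^{[j]}(b,w)=\sum_{k\ge0}(\Ad_{k\lambda_j}B_j)(b,w).\]
Also put $I_j(w)=K(w,w+e_j)B_j(w+e_j,w)$. Then
\begin{equation}\label{ray}
K(w,w+e_j)\,S^{[j]}(w+e_j,w)=\sum_{k\ge0}I_j(w+k\lambda_j).
\end{equation}

\begin{lemma}\label{green}
\begin{enumerate}
\item If $d_j\ge1$, then $m(b)^{1/2}S^{[j]}(b,w)=O(h^{-2}e^{M|u(w)|-|u(b)|/5})$.
\item On the set where $d_i\ge1$ and $d_j\ge1$, the difference $S^{[i]}-S^{[j]}$ is negligible.
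\item Let $S(b,w)=S^{[j]}(b,w)$ for the least $j$ with $d_j\ge1$. Then $KS-1$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $j=1$, and put $b'=b+k\lambda_1$ and $w'=w+k\lambda_1$. The $a_n$ may grow only at $p_3$, and the $a_n^*$ only at $p_2$. On the amoeba, $m$ is comparable to $\max(e^{u_2},e^{u_3})$. Moreover
\[(u_2-u_3)(b')\le(u_2-u_3)(w)=(u_2-u_3)(w').\]
So this growth costs only a factor $e^{M|u(w)|}$, and
\[B_1(b',w')=O\big(h^{-1}e^{M|u(w)|}\,m(b')^{-1/2}e^{-|u(b')|/4}\big).\]
The prefactor in $\Ad_{k\lambda_1}$ is at most $e^{-2krh}$. We also have $m(b)\le e^{2krh}m(b')$ and $|u(b)|\le|u(b')|+\sqrt6\,krh$. Summing over $k$ proves (1).

(2) Take $\{i,j\}=\{1,2\}$, and consider
\[T=(1-\Ad_{\lambda_2})B_1-(1-\Ad_{\lambda_1})B_2.\]
The corresponding formal operator is zero, because $\Ad_{\lambda_1}$ and $\Ad_{\lambda_2}$ commute. Use the bases of Lemma~\ref{finite} adapted to $p_2$ for $\hat B_1$, and to $p_1$ for $\hat B_2$. Conjugation by $U^\lambda$ preserves the product of the two weights of a tensor. So each of the four terms of $T$ is bounded by $h^{-1}$ times a finite sum of products $m^{-1/2}\omega_\nu(b)\,m^{-1/2}\omega_{\nu^*}(w)$, with
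\[\nu_1+\nu_1^*\ge-\tfrac12,\qquad\nu_2+\nu_2^*\ge-\tfrac12.\]
By Lemma~\ref{calculus}, $T$ itself satisfies the same bound with $h^N$ in place of $h^{-1}$.

For $\lambda=k\lambda_1+l\lambda_2$ with $k,l\ge0$, we have $u(\lambda)=rh(l-2k,\,k-2l,\,k+l)$. Each of the above products, evaluated at $(b+\lambda,w+\lambda)$, is therefore at most
\[e^{M|u(b)|+M|u(w)|}\,e^{rh(k+l)/2}.\]
The prefactor in $\Ad_\lambda$ is at most $e^{-2rh(k+l)}$. So the four series in $\sum_{k,l\ge0}\Ad_\lambda T$ converge absolutely, and their total is negligible. This total telescopes to $S^{[1]}-S^{[2]}$.

(3) If $w'\ne w$, then $(w'-w)_j\ge1$ for some $j$. By (2), we may use $S^{[j]}$ in all three terms of $(KS)(w',w)$. This gives $\sum_k\Ad_{k\lambda_j}(KB_j)(w',w)$, which is negligible because $\hat K\hat B_j=0$. So up to a negligible kernel, $KS$ is diagonal, with entries
\[\Delta(w)=\sum_j\sum_{k\ge0}I_j(w+k\lambda_j).\]
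In the same way $SK$ is diagonal, with entries $\Delta'(b)$ say. The identity $(KS)K=K(SK)$ shows that $\Delta(w)-\Delta'(b)$ is negligible for adjacent $w,b$. Summing along paths, $\Delta(w)$ equals a constant $\Delta$ up to a negligible error.

To compute $\Delta$, fix a line $w_1=n$ with $hn$ bounded. Choose $r$ consecutive points $w$ on it at which $u_1-\max(u_2,u_3)$ is close to a large constant. The rays from these points in the directions $-\lambda_1$, $\lambda_2$ and $\lambda_3$ keep away from the amoeba, so their contributions are exponentially small. Hence $\sum_{w_1=n}I_1(w)=r\Delta+O(h^{N-M})$. Since
\[[K,\tau]=\big(\tau_0(-3hw_1-3h)-\tau_0(-3hw_1)\big)K_1,\]
summing over $n$ gives $\Tr([K,\tau]B_1)=-r\Delta+O(h^{N-M})$. By Lemmas~\ref{calculus} and~\ref{finite}, $\Delta=1+O(h^{N-M})$.
\end{proof}

We now apply Lemma~\ref{compare}. For $|u(w)|\le C_1\log(1/h)$, let $\psi_w(b)$ be $m(b)^{1/2}m(w)^{1/2}S(b,w)$ when $|u(b)|\le C_2\log(1/h)$, and zero otherwise. Lemma~\ref{green}(1) controls the error at the cutoff, and Lemma~\ref{green}(3) controls it inside. Given $C_1$, we can make $\|\tilde K\psi_w-\delta_w\|_1$ smaller than any prescribed power of $h$ by choosing first $C_2$ and then $N$ large.

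Taking $C_1=7$ verifies the hypothesis of Lemma~\ref{compare}. Then, taking $C_1$ arbitrary and using \eqref{ray}, we find that whenever $Z\ne0$,
\begin{equation}\label{prob}
\pr_j(w)=\sum_{k\ge0}I_j(w+k\lambda_j)+O(h^{N'})\qquad\text{for }|u(w)|\le C_1\log(1/h).
\end{equation}
Here $N'$ is as large as we like when $N$ is large. On the half-plane $u_j\le2$, both $\pr_j(w)$ and the sum in \eqref{prob} are $O(h^{-C}e^{-c|u(w)|})$, for fixed $C,c>0$. For $\pr_j$ this follows from Lemma~\ref{compare}, since $\tilde K(w,w+e_j)=O(1/m)$ there. For the sum it follows from the weights in Lemma~\ref{finite}, since the half-plane contains only the end $p_j$ of the amoeba.

\subsection{Expected colour counts}
We can now prove parts (1) and (2) of Proposition~\ref{key}. For $\eta\in\C^r$ put $\partial_\eta=\sum\eta_ct_c\,\partial/\partial t_c$. Choose a partition of unity $\varphi_1+\varphi_2+\varphi_3=1$ on $\Pi$, with bounded derivatives, such that $\varphi_j=0$ where $u_j\ge1$. With $f_k=w-e_{j+2}-k\ell_j$, define the finite sums
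\[\Phi_j'(w)=\sum_{k\ge0}\varphi_j(u(f_k))\,\eta_{\chi(f_k)},\qquad\Phi_j(w)=\sum_{k\ge0}\Phi_j'(w-k\lambda_j).\]
They are supported in $u_j\le2$. Assume that $Z\ne0$. By \eqref{height}, \eqref{prob} and the tail bounds that follow it,
\begin{equation}\label{trace}
\begin{aligned}
\partial_\eta\log Z&=\sum_j\sum_w\Phi_j'(w)\,(\pr_j-\pr_j^0)(w)\\
&=\sum_j\Big(\Tr(\Phi_jK_jB_j)-\sum_{w\in\text{sector }j}\Phi_j'(w)\Big)+O(h^{N''}),
\end{aligned}
\end{equation}
where $N''$ is again as large as we like.

By the Euler--Maclaurin formula, $\Phi_j'$ and $\Phi_j$ have asymptotic expansions in powers of $h$. The coefficients are smooth functions of $(u(w),\chi(w))$ with polynomially bounded derivatives, supported in $u_j\le2$. The expansions start at $h^{-1}$ and $h^{-2}$ respectively. They start one order later if $\sum\eta_c=0$, because $\chi(\ell_j)$ generates $\Z/r$.

Sector $j$ meets $\{u_j\le2\}$ in a bounded region of $\Pi$. So the second sum in \eqref{trace} has an Euler--Maclaurin expansion, independent of $\xi$. The trace has an expansion on $\cO$ by Lemmas~\ref{calculus} and~\ref{finite}: its integrand vanishes near $p_{j+1}$ and $p_{j+2}$, and decays exponentially at $p_j$.

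In particular, for fixed small $h$, the form $d_\bs\log Z$ is bounded outside the zero set of $Z$, on a neighbourhood of our compact set. The holomorphic function $Z(\cdot,\eps)$ is not identically zero, since it is positive for positive weights. It therefore has no zeros there. This proves Proposition~\ref{key}(1).

It remains to find the leading terms. Take $j=1$, so that $\hat U_1$ has leading term $\bar Y^r$. For $A=\varphi(u,c)K_1$, let $\mathsf a\colon\mathcal N\to\mathcal C$ be the map induced by $A_0$. Then
\[\Tr(\hat A\hat B_1)=h^{-1}\Tr\big((D^{-1}-\bar Y^rD^{-1}\bar Y^{-r})\,\mathsf a\big)+O(1).\]
The trace on the right is the integral of a smooth kernel over the diagonal. The kernel of $D^{-1}$ is a Cauchy kernel plus a smooth function, and the factor $1-\bar Y(p)^r/\bar Y(p')^r$ vanishes on the diagonal. So the value on the diagonal is determined by the principal symbol \eqref{symbol}, and is independent of $\xi$. For $\sum\eta_c=0$, this shows that \eqref{trace} starts at $h^{-2}$, with leading coefficient independent of $\xi$. That coefficient defines $\beta$.

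If $\varphi$ does not depend on the colour, then $\mathsf a=\varphi P_1$. The inverse of $\partial/\partial\log Y$ has singular part $1/\pi(\log\bar Y-\log\bar Y')$. So by \eqref{symbol} the leading term is
\begin{equation}\label{lead}
\frac r{6\pi h}\int_\Sigma\varphi\;\frac i2\,d\log Y\wedge d\log\bar Y=\frac1{3h}\int\varphi\,\partial_1^2\cR\,dA.
\end{equation}
The equality is Jensen's formula in the variable $x_1$. Here $\partial_1=\partial/\partial u_1$, and functions on $\Pi$ are extended to $\R^3$ invariantly under translation by $(1,1,1)$.

Now let $\eta=(1,\dots,1)$, so that $\partial_\eta=-\partial_\eps$. A step $-\ell_1$ changes $u$ by $3he_1$ modulo $(1,1,1)$. To leading order, therefore,
\[\Phi_1'=-3rh\,\partial_1\Phi_1,\qquad\partial_1^2\Phi_1=\frac{\varphi_1}{9rh^2}.\]
White vertices have density $1/(9h^2)$ with respect to $dA$, and $\pr_1^0=\frac1r\partial_1\cR_0$. So the sum over sector $1$ in \eqref{trace} has leading term $\frac1{3h}\int\Phi_1\,\partial_1^2\cR_0\,dA$. By \eqref{lead}, the term $j=1$ of \eqref{trace} has leading term
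\[\frac1{3h}\int\Phi_1\,\partial_1^2(\cR-\cR_0)\,dA=\frac1{27rh^3}\int\varphi_1\,(\cR-\cR_0)\,dA.\]
Summing over $j$ gives $V/(108h^3)=2V/\eps^3$. This completes the proof of Proposition~\ref{key}. \qed

\end{document}
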